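\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gr}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\abs}[1]{\left|{#1}\right|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Zelevinsky models in the archimedean case]{Zelevinsky models for the general linear group over an archimedean field}
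\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the highest derivative of any irreducible representation of $\GL_n(\R)$ or $\GL_n(\C)$ is irreducible.
Hence, every irreducible representation has a unique Zelevinsky model.
We also obtain archimedean versions of Zelevinsky's classification and of the M\oe glin--Waldspurger dimension formula for these groups.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
The aim of this paper is to prove, for $\GL_n(\R)$ and $\GL_n(\C)$, Zelevinsky's theorem on highest derivatives
and its main consequences.

Over a non-archimedean field, Zelevinsky showed that the highest derivative of an irreducible representation of $\GL_n$
is irreducible \cite[\S8]{Ze}. It follows that the representation has a unique model with respect to a suitable,
possibly degenerate, character of the maximal unipotent subgroup.
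This \emph{Zelevinsky model} takes the place of the Whittaker model for non-generic representations.
It is the setting of the formula of Lapid--Mao for the inner product of a Speh representation \cite{LM},
and of the Plancherel formula of Lapid--Offen for the space of symplectic forms \cite{LO}.
M\oe glin--Waldspurger related models of this kind to the leading term of the character expansion \cite{MW}.

In the archimedean case, uniqueness for generic representations is Shalika's theorem \cite{Sh}.
Derivatives were introduced by Aizenbud--Gourevitch--Sahi \cite{AGS1,AGS2}.
Building on \cite{Sa,GS}, they proved that the highest derivative of an irreducible \emph{unitarizable} representation is irreducible.
Gomez--Gourevitch--Sahi determined which generalized Whittaker models a representation admits \cite{GGS},
and Wu--Zhang developed the theory of derivatives further \cite{WZ}.
The case of an arbitrary irreducible representation is posed as an open problem in Gourevitch's appendix to \cite{LO}.
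As far as we know, it has remained open.

\subsection{}
Let $F$ be $\R$ or $\C$, with normalized absolute value $\abs{\cdot}$, and let $G_n=\GL_n(F)$.
By a representation we mean a Casselman--Wallach representation, i.e., a smooth, admissible Fr\'echet representation
of moderate growth and finite length. Linear forms are continuous, and coinvariants are Hausdorff coinvariants.
Fix a non-trivial unitary character $\psi$ of $F$.

For $1\le k\le n$ let $R_k\supset U_k$ be the unipotent radicals of the standard parabolic subgroups of types
$(n-k,1,\dots,1)$ and $(n-k+1,1,\dots,1)$ respectively. Consider on both groups the character
\[
\psi_k(u)=\psi(u_{n-k+1,n-k+2}+\dots+u_{n-1,n}).
\]
The $k$-th \emph{derivative} and \emph{pre-derivative} of $\pi$ are the spaces of coinvariants
\[
D^k(\pi)=\pi_{R_k,\psi_k},\qquad E^k(\pi)=\pi_{U_k,\psi_k}.
\]
The group $G_{n-k}$, embedded in the upper left corner, acts on both.

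If $\pi$ is irreducible, then the variety of its annihilator is the closure of a nilpotent orbit.
We denote the Jordan type of this orbit by $\lambda(\pi)$ and call it the \emph{partition} of $\pi$.
(For $F=\C$ the orbit is a product of two orbits of the same type.)
Thus, $\lambda(\pi)=(n)$ if $\pi$ is generic, and $\lambda(\pi)=(1^n)$ if $\pi$ is finite-dimensional.

Our main result is as follows.

\begin{theorem}\label{thm: main}
Let $\pi$ be an irreducible representation of $G_n$. Write $\lambda(\pi)=(\lambda_1\ge\dots\ge\lambda_l)$ and $d=\lambda_1$.
Then, $D^k(\pi)=0$ for $k>d$, while $D^d(\pi)$ is an irreducible representation of $G_{n-d}$ with partition $(\lambda_2,\dots,\lambda_l)$.
\end{theorem}

Let $N$ be the group of upper unitriangular matrices.
For a partition $\lambda$ of $n$ let $P_\lambda$ be the standard parabolic subgroup with Levi subgroup
$M_\lambda=G_{\lambda_l}\times\dots\times G_{\lambda_1}$.
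Let $\psi_{N,\lambda}$ be the character of $N$ obtained by applying $\psi$ to the sum of the superdiagonal entries that lie in $M_\lambda$.
The $(N,\psi_{N,\lambda})$-coinvariants of $\pi$ are $D^{\lambda_l}\cdots D^{\lambda_1}(\pi)$. Iterating Theorem \ref{thm: main} we get

\begin{corollary}\label{cor: main}
For every irreducible representation $\pi$ of $G_n$ we have
\[
\dim\Hom_N(\pi,\psi_{N,\lambda(\pi)})=1.
\]
\end{corollary}

\subsection{}
Next, we consider generalized Whittaker models.
Take an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\mathfrak{gl}_n(F)$ with $f$ of Jordan type $\lambda$.
Let $U_\lambda$ be the unipotent group whose Lie algebra is spanned by the eigenspaces of $\operatorname{ad}h$ of eigenvalue at least $2$
and by a subspace of the $1$-eigenspace that is Lagrangian for $\tr(f[\cdot,\cdot])$. (We use the choice made in \cite[Appendix A]{LO}.)
Set $\psi_\lambda(\exp X)=\psi(\tr fX)$ and
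\[
\Wh_\lambda(\pi)=\Hom_{U_\lambda}(\pi,\psi_\lambda).
\]
The finite $W$-algebra attached to $f$ acts on this space.

In the non-archimedean case $\Wh_{\lambda(\pi)}(\pi)$ is a line. Here it need not be:
if $\pi$ is finite-dimensional, then it is the whole dual of $\pi$.
Let $m(\pi)$ be the multiplicity of the associated cycle of $\pi$ \cite{Vo}.
By \cite{SV}, this is the coefficient of the leading term in the asymptotic expansion of the character of $\pi$.

\begin{theorem}\label{thm: MW}
Let $\pi$ be irreducible and $\lambda=\lambda(\pi)$. Then, $\Wh_\lambda(\pi)$ is a simple module over the finite $W$-algebra, and
\[
\dim\Wh_\lambda(\pi)=m(\pi).
\]
\end{theorem}

Formulas of this type go back to Matumoto, who studied complex groups \cite{Ma1} and the principal nilpotent orbits of real groups \cite{Ma2}.
The finite-dimensionality of $\Wh_{\lambda(\pi)}(\pi)$ is proved in \cite{GGS}.

\subsection{}
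Finally, Zelevinsky models classify irreducible representations.
Let $J_\lambda(\pi)$ be the normalized Jacquet module of $\pi$ with respect to $P_\lambda$.
It is a representation of $M_\lambda$, and its Whittaker functionals are the elements of $\Hom_N(\pi,\psi_{N,\lambda})$.
The Whittaker functor is exact \cite{CHM}. Hence, by Corollary \ref{cor: main}, if $\pi$ is irreducible and $\lambda=\lambda(\pi)$,
then $J_\lambda(\pi)$ has exactly one generic constituent. We denote it by $\sigma(\pi)$.

For characters $\chi,\chi'$ of $F^*$ write $\chi\succ\chi'$ if $\chi/\chi'$ is $\abs{x}x^r$ (for $F=\R$)
or $\abs{x}x^r\bar x^s$ (for $F=\C$) with integers $r,s\ge0$.
An \emph{array} of shape $\lambda$ is a family of characters $\chi_{i,j}$ of $F^*$, $1\le i\le l$, $1\le j\le\lambda_i$,
such that $\chi_{i,j}\succ\chi_{i+1,j}$ whenever both are defined.
It gives rise to the representation $\sigma_l\otimes\dots\otimes\sigma_1$ of $M_\lambda$,
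where $\sigma_i$ is the unique generic constituent of the principal series $\chi_{i,1}\times\dots\times\chi_{i,\lambda_i}$.

\begin{theorem}\label{thm: class}
For each partition $\lambda$ of $n$, the map $\pi\mapsto\sigma(\pi)$ is a bijection between the irreducible representations of $G_n$ with partition $\lambda$
and the representations of $M_\lambda$ that arise from arrays of shape $\lambda$.
\end{theorem}

In the non-archimedean case the analogous condition is $\chi/\chi'=\abs{\cdot}$, and the columns are Zelevinsky's segments.
In our case a column is the datum of a finite-dimensional representation.

\subsection{}
The non-archimedean argument does not apply, because $D^d$ is not exact and the map $E^d(\pi)\to D^d(\pi)$ need not be injective.
We use instead a tool that exists only in the archimedean case, namely tensoring with finite-dimensional representations.

The proof has three steps. First, a sequence of translation functors leads from any irreducible representation,
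through irreducible representations, to a very singular product of characters, whose pre-derivative is known.
Second, we enlarge the dual of $E^d(\pi)$ to a module over the Lie algebra of $G_n$.
This construction commutes with translation functors, and the simplicity of the module passes back along the sequence.
Third, the dual of $D^d(\pi)$ is the highest weight space of this simple module.

The first step relies on a theorem of Chuang--Rouquier \cite{CR}, and on a count in the Grothendieck group of the kind carried out in \cite{BMSZ}.
The second relies on the exactness theorem of \cite{AGS1,AGS2} and on Skryabin's equivalence.
The use of translation functors for $W$-algebras, and the tableaux of \S\ref{sec: class}, follow Brundan--Kleshchev \cite{BK}.
Algebraic restriction functors to $W$-algebras were studied by Losev \cite{Lo}.
Parametrizations of Harish-Chandra modules by tableaux and signs appear in \cite{Tr}.
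Since we use the results of \cite{AGS1,AGS2}, we make no claim about groups other than $\GL_n$.

\subsection{Notation}
The following notation is used throughout.
\begin{itemize}
\item $\fg$ is the complexified Lie algebra of $G_n$, and similarly for subgroups. If $F=\C$, then $\fg=\mathfrak{gl}_n(\C)\times\mathfrak{gl}_n(\C)$.
\item $\times$ is normalized parabolic induction.
\item A finite-dimensional representation is \emph{algebraic} if it is an algebraic representation of $G_n$, viewed as a group over $\R$.
For each $\R$-embedding $\iota:F\to\C$ we have the standard representation $V_\iota$.
\item An infinitesimal character is a multiset of $n$ complex numbers for each $\iota$.
Its elements are called \emph{entries}. For a character of $G_m$ each multiset is a \emph{segment} $\{a,a+1,\dots,a+m-1\}$.
A \emph{class} is an element of $\C/\Z$.
\item Partitions are ordered by dominance. $\M^{\le\lambda}$ is the category of representations all of whose constituents have partition $\le\lambda$.
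It is stable under tensoring with finite-dimensional representations, since this does not change the variety of the annihilator.
\item The \emph{depth} of a representation is the largest part that occurs in the partition of a constituent.
\end{itemize}

\section{Preliminaries}

\subsection{}
We will use the following facts about pre-derivatives.
\begin{enumerate}
\item[(D1)] On the category of representations of $G_n$ of depth $\le d$, the functor $E^d$ is exact and takes values in
(Casselman--Wallach) representations of $G_{n-d}$. On this category $E^k=0$ for $k>d$ \cite{AGS1,AGS2}.
\item[(D2)] Let $\chi_i$ be a character of $G_{n_i}$, $i=1,\dots,d$. Then, up to a twist by a power of $\abs{\det}$,
\[
E^d(\chi_1\times\dots\times\chi_d)\simeq\chi_1|_{G_{n_1-1}}\times\dots\times\chi_d|_{G_{n_d-1}}
\]
\cite{AGS1,AGS2}. Recall that the variety of the annihilator of $\chi_1\times\dots\times\chi_d$ is the closure of the Richardson orbit,
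whose type is the transpose of $(n_1,\dots,n_d)$.
\item[(D3)] $\Wh_\lambda(\pi)$ is naturally isomorphic to the dual of $E^{\lambda_l}\cdots E^{\lambda_1}(\pi)$.
It is non-zero if $\pi$ is irreducible and $\lambda=\lambda(\pi)$ \cite{GGS}.
In particular, $E^d(\pi)\ne0$ if $\pi$ is irreducible of depth $d$.
\end{enumerate}

We also need a lower bound for the depth.
\begin{enumerate}
\item[(D4)] Let $\pi$ be irreducible. Suppose that for some $\iota$ its infinitesimal character has entries $a_1,\dots,a_r$, in distinct classes,
with multiplicities $m_1,\dots,m_r$. Then, the depth of $\pi$ is at least $m_1+\dots+m_r$.
\end{enumerate}
Indeed, by Duflo's theorem the annihilator of $\pi$ is that of a simple highest weight module.
By Joseph's theorem (\cite{Jo}; see \cite{BMW} for arbitrary weights), its partition is the row-wise sum, over the classes,
of the Robinson--Schensted shapes of the sequences of entries in each class.
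The first row of such a shape has the length of a longest weakly increasing subsequence, which is at least the multiplicity of any entry.

\subsection{}\label{sec: skr}
Let $(U,\psi_U)$ be either $(U_k,\psi_k)$ or $(U_\lambda,\psi_\lambda)$.
The enveloping algebra of $\fu$ acts on $(U,\psi_U)$-equivariant linear forms by a character. Let $I$ be its kernel.
A $\fg$-module $M$ is called \emph{$I$-torsion} if every vector is killed by a power of $I$.
We write $M^I$ for the subspace killed by $I$.

Skryabin's theorem \cite{Sk,GG,BG} asserts that
\begin{enumerate}
\item[(S)] $M\mapsto M^I$ is an equivalence between $I$-torsion $\fg$-modules and modules over the corresponding finite $W$-algebra.
In particular, it is exact and faithful.
\end{enumerate}
It applies to $U_k$ because the grading defined by the parabolic subgroup of type $(n-k+1,1,\dots,1)$ is a good grading
for the nilpotent element of type $(k,1^{n-k})$ that defines $\psi_k$.
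For $k=n$ the $W$-algebra is the center of $U(\fg)$, and (S) is due to Kostant \cite{Ko}.

\section{Basic representations}\label{sec: basic}

\subsection{}
Let $\Gr$ be the direct sum over $n\ge0$ of the complexified Grothendieck groups of representations of $G_n$.
It is a commutative ring with respect to $\times$.

Suppose that $\pi$ has a generalized infinitesimal character.
The infinitesimal characters in $\pi\otimes V_\iota$ are obtained by adding $1$ to a single $\iota$-entry.
Let $e_{\iota,a}\pi$ be the summand in which an entry $a$ is replaced by $a+1$.
Similarly, let $f_{\iota,a}\pi$ be the summand of $\pi\otimes V_\iota^*$ in which an entry $a+1$ is replaced by $a$.
These exact functors are adjoint to each other on both sides.
They act on $\Gr$ by derivations, since in $\Gr$ we have
\[
(\pi_1\times\pi_2)\otimes V_\iota=(\pi_1\otimes V_\iota)\times\pi_2+\pi_1\times(\pi_2\otimes V_\iota),
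\]
and likewise for $V_\iota^*$.

For a class $c$ let $\V_c$ be the vector space with basis $v_a$, $a\in c$.
Let $e_a$ and $f_a$ be the elementary operators $v_a\mapsto v_{a+1}$ and $v_{a+1}\mapsto v_a$.

\begin{lemma}\label{lem: ring}
There is an isomorphism of rings
\[
\Gr\simeq\begin{cases}\bigotimes_c\Sym(\V_c\oplus\V_c\oplus\wedge^2\V_c)&F=\R,\\ \bigotimes_c\Sym(\V_c\otimes\V_c)&F=\C,\end{cases}
\]
under which $e_{\iota,a}$ and $f_{\iota,a}$ become the derivations induced by $e_a$ and $f_a$.
(For $F=\C$, the two embeddings act on the two factors of $\V_c\otimes\V_c$.)
The weight spaces correspond to the infinitesimal characters.
\end{lemma}

\begin{proof}
By the Langlands classification, $\Gr$ is the polynomial ring on the characters of $F^*$ and, if $F=\R$,
the essentially square-integrable representations $\delta(a,b)$ of $G_2$, where $a-b\in\Z_{>0}$.
For $F=\C$ the characters are $x^a\bar x^b$ with $a-b\in\Z$, and the lemma follows.

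Let $F=\R$. The characters with entry in $c$ form two orbits under multiplication by powers of $x$.
Each orbit spans a copy of $\V_c$.
Fix a character $\eta_c$ of $G_2$ with entries in $c$. For $a>b$ in $c$, let $Z(a,b)$ be the unique twist by $\eta_c$
of an irreducible algebraic representation that has infinitesimal character $\{a,b\}$.
In $\Gr$, the sum $\delta(a,b)+Z(a,b)$ is a product of two characters.
Thus, we may use $Z(a,b)$ as a generator instead of $\delta(a,b)$.
By the Clebsch--Gordan rule, the $Z(a,b)$ span a copy of $\wedge^2\V_c$.
\end{proof}

\subsection{}
Choose a \emph{base point} $a_c$ in each class $c$. We say that a representation is \emph{in range} if all its entries lie in
$\bigcup_c(a_c+\Z_{\ge0})$. Any given representation is in range for a suitable choice of base points.

Let $\Gr^+\subset\Gr$ be the span of the irreducible representations that are in range.
It is described as in Lemma \ref{lem: ring}, with $\V_c$ replaced by the span of the $v_{a_c+j}$, $j\ge0$.
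We consider on $\Gr^+$ only the operators $e_{\iota,a}$, $f_{\iota,a}$ with $a\in\bigcup_c(a_c+\Z_{\ge0})$.
In this way $\Gr^+$ is a polynomial representation of a direct sum of copies of $\mathfrak{gl}_\infty$.
In particular, it is semisimple, and each submodule is generated by its \emph{primitive} vectors, i.e., those killed by all the $f_{\iota,a}$.

We call a representation \emph{basic} if it has the form $\chi_1\times\dots\times\chi_d$,
where each $\chi_i$ is a character of some $G_{n_i}$ whose segments start at a base point.
For a given class and size there are two such characters if $F=\R$, and one if $F=\C$.
Let $\mu^c_j$ be the number of factors of class $c$ with $n_i\ge j$.
This is the multiplicity of the entry $a_c+j-1$. Each $\mu^c$ is a partition, and the transpose of $(n_1,\dots,n_d)$ is $\sum_c\mu^c$.

\begin{proposition}\label{prop: basic}
\begin{enumerate}
\item A basic representation $\Pi=\chi_1\times\dots\times\chi_d$ is irreducible, and so is $E^d(\Pi)$.
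Moreover, $\Pi$ determines the $\chi_i$ up to order.
\item The basic representations form a basis for the space of primitive vectors of $\Gr^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove irreducibility by induction on $n$, for all choices of base points.
By (D2), $E^d(\Pi)$ is basic for a translated set of base points, so it is irreducible.
Every constituent of $\Pi$ has depth at most $d$.
The base points occur in its infinitesimal character with total multiplicity $d$, so by (D4) its depth is exactly $d$.
By (D3), it is not killed by $E^d$. Since $E^d$ is exact, $\Pi$ has only one constituent.

A product of irreducible representations has a constituent whose Langlands parameter is the sum of their parameters \cite{Ta}.
Hence, the parameter of $\Pi$ is the sum of those of the $\chi_i$.
If $F=\R$, the multiplicity in this parameter of $\operatorname{sgn}^\epsilon\abs{\cdot}^{a_c+j-1}$ is the number of factors of class $c$,
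sign $\epsilon$ and size $\ge j$. So the $\chi_i$ are determined. If $F=\C$, they are already determined by the infinitesimal character.

Tensoring a character with $V_\iota^*$ lowers the first entry of its segment.
Therefore, the $\chi_i$ are primitive, and so is $\Pi$. By the first part, the basic representations are linearly independent.
It remains to count the primitive vectors, and we may do so one class at a time.
Write $S_\mu$ for the Schur functor. For $F=\C$ we have
\[
\Sym(\V\otimes\V)=\bigoplus_\mu S_\mu\V\otimes S_\mu\V,
\]
and there is one basic representation for each $\mu$.
For $F=\R$ we have $\Sym(\V\oplus\wedge^2\V)=\bigoplus_\nu S_\nu\V$.
By Pieri's rule, $S_\mu\V$ therefore occurs in $\Sym(\V\oplus\V\oplus\wedge^2\V)$ with multiplicity
\[
\prod_j(\mu_j-\mu_{j+1}+1).
\]
This is the number of ways to choose the signs of $\mu_j-\mu_{j+1}$ unordered factors of size $j$, for all $j$.
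\end{proof}

The span $\Gr^+_{\le\lambda}$ of the irreducible representations in range with partition $\le\lambda$ is a submodule of $\Gr^+$.
Since basic representations are irreducible, we infer

\begin{corollary}\label{cor: span}
$\Gr^+_{\le\lambda}$ is the direct sum of the simple submodules generated by the basic representations with partition $\le\lambda$.
The submodule generated by $\Pi$ is isomorphic to $\bigotimes_{c,\iota}S_{\mu^c}$.
\end{corollary}

\subsection{}
Let $\pi$ and $\pi'$ be irreducible. We write $\pi\to\pi'$ if there is an algebraic representation $Y$ such that $\pi'$ is the entire summand of
$\pi\otimes Y$ with some generalized infinitesimal character.
In this case there are non-zero maps $\pi'\to\pi\otimes Y\to\pi'$. By adjunction we get a surjection and an injection
\begin{equation}\label{eq: adj}
\pi'\otimes Y^*\twoheadrightarrow\pi,\qquad\pi\hookrightarrow\pi'\otimes Y^*.
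\end{equation}
In particular, $\lambda(\pi)=\lambda(\pi')$.

\begin{lemma}\label{lem: chain}
For every irreducible $\pi$ in range there is a sequence $\pi\to\dots\to\Pi$ of irreducible representations that ends with a basic one.
\end{lemma}

\begin{proof}
If $\pi$ is primitive, then it is basic by Proposition \ref{prop: basic}.
Otherwise, choose $f=f_{\iota,a}$ with $f\pi\ne0$, and let $m$ be maximal such that $f^m\pi\ne0$.

The pair $(e_{\iota,a},f_{\iota,a})$ is an $\mathfrak{sl}_2$-categorification in the sense of \cite{CR}.
Indeed, the requirements on the Grothendieck group follow from Lemma \ref{lem: ring}.
The two natural transformations are given, as in \cite[\S7.4]{CR}, by the Casimir tensor of the $\iota$-factor of $\fg$
and by the interchange of two copies of the standard representation. The relations between them hold for every $\fg$-module.
The summands $f_{\iota,a}$, for varying $a$, are the generalized eigenspaces of the Casimir tensor,
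because the change in the Casimir eigenvalue determines $a$.

By \cite[Proposition 5.20]{CR}, the top divided power $\pi'=f^{(m)}\pi$ of a simple object is simple.
This divided power is the image of the antisymmetrizer in $f^m\pi$.
In other words, it is the summand of $\pi\otimes\wedge^mV_\iota^*$ in which $m$ entries $a+1$ are replaced by $a$.
Thus, $\pi\to\pi'$. The representation $\pi'$ is in range and the sum of its entries is smaller by $m$, so the process terminates.
\end{proof}

\section{Proof of Theorem \ref{thm: main}}

\subsection{}
Fix a partition $\lambda$ of $n$. Let $d=\lambda_1$ and $G'=G_{n-d}$, and let $K'$ be the standard maximal compact subgroup of $G'$.
We consider the two triples
\[
(U,\psi_U,C)=(U_d,\psi_d,K')\quad\text{and}\quad(U,\psi_U,C)=(U_\lambda,\psi_\lambda,1).
\]
The second will be used in \S\ref{sec: MW}. In both cases $C$ normalizes $U$ and fixes $\psi_U$.

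For a representation $\pi$ of $G_n$, let $\W(\pi)$ be the space of $C$-finite linear forms on $\pi$ that are killed by a power of $I$
(see \S\ref{sec: skr}). Since $\fu$ acts nilpotently on $\fg$, this is an $I$-torsion $(\fg,C)$-module.
Since $\fu$ acts nilpotently on any algebraic representation $Y$, we have
\begin{equation}\label{eq: tensor}
\W(\pi\otimes Y)=\W(\pi)\otimes Y^*.
\end{equation}
Clearly, $\W$ respects the decomposition according to generalized infinitesimal characters.

\begin{proposition}\label{prop: simple}
Assume that $\pi\mapsto\W(\pi)^I$ is exact on $\M^{\le\lambda}$, and that $\W(\Pi)$ is a simple $(\fg,C)$-module
for every basic $\Pi$ with partition $\lambda$ (for any choice of base points).
Then, $\W(\pi)$ is a simple $(\fg,C)$-module for every irreducible $\pi$ with partition $\lambda$.
\end{proposition}

\begin{proof}
By (S), the contravariant functor $\W$ is itself exact on $\M^{\le\lambda}$.
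In view of Lemma \ref{lem: chain}, it is enough to show that if $\pi\to\pi'$ and $M'=\W(\pi')$ is simple, then so is $M=\W(\pi)$.

Let $Y$ be as in the definition of $\pi\to\pi'$. For a subquotient $A$ of $M$, let $T(A)$ be the summand of $A\otimes Y^*$
with the infinitesimal character of $M'$. The functor $T$ is exact, and $T(M)=M'$ by \eqref{eq: tensor}. In particular, $M\ne0$.
By \eqref{eq: adj} and the exactness of $\W$, the module $M$ is both a submodule and a quotient of $M'\otimes Y$.

If $A$ is a non-zero submodule of $M$, then
\[
\Hom(A\otimes Y^*,M')=\Hom(A,M'\otimes Y)\ne0,
\]
so that $T(A)\ne0$. If $B$ is a non-zero quotient of $M$, then
\[
\Hom(M',B\otimes Y^*)=\Hom(M'\otimes Y,B)\ne0,
\]
so that $T(B)\ne0$. As $T(M)$ is simple, there is no exact sequence $0\to A\to M\to B\to0$ with $A$ and $B$ both non-zero.
\end{proof}

\subsection{}
For the rest of this section we take the first triple.
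Then, $\W(\pi)^I$ is the Harish-Chandra module of the contragredient of $E^d(\pi)$.
By (D1), it is a $(\fg',K')$-module of finite length, and it is exact in $\pi\in\M^{\le\lambda}$.
If $\Pi$ is basic with partition $\lambda$, then $\W(\Pi)^I$ is a simple $(\fg',K')$-module by Proposition \ref{prop: basic}.
Hence, $\W(\Pi)$ is simple by (S). Thus, Proposition \ref{prop: simple} applies.

Let $\pi$ be irreducible with partition $\lambda$. We have shown that
\[
M=\W(\pi)\text{ is a simple $(\fg,K')$-module.}
\]
The vanishing of $D^k(\pi)$ for $k>d$ follows from (D1).
Being a quotient of $E^d(\pi)$ by a closed invariant subspace, $D^d(\pi)$ is a representation of $G'$.
The Harish-Chandra module of its contragredient is
\[
M^0=(M^I)^{\mathfrak v},
\]
where $\mathfrak v$ corresponds to the part of the $(n-d+1)$-th column above the diagonal.
(Note that $\mathfrak v$ normalizes $\fu$ and fixes $\psi_d$, so it acts on $M^I$.)

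\begin{lemma}
$M^0$ is a simple $(\fg',K')$-module.
\end{lemma}

\begin{proof}
Let $z=\operatorname{diag}(I_{n-d},0)\in\fg'$, and write $\fg=\bar\fn\oplus\fl\oplus\fn$ for the eigenspaces of $\operatorname{ad}z$
with eigenvalues $-1,0,1$. Thus, $\fl=\fg'\oplus\fg''$, where $\fg''$ corresponds to $G_d$ in the lower right corner.

The element $z$ is central in $\fg'$, so it acts on $M^I$ locally finitely and with finitely many eigenvalues.
Since $\mathfrak v\subset\fn$ raises these eigenvalues and $M^I\ne0$, we have $M^0\ne0$.
Also, $z$ acts locally finitely on $M=U(\fg)M^I$.

The character $\psi_d$ is trivial on $\fn$, and it is non-degenerate on the standard maximal nilpotent subalgebra of $\fg''$.
Therefore, $M^0$ is the space of $\fg''$-Whittaker vectors in $M^\fn$. In particular, $M^\fn\ne0$.

We claim that $M^\fn$ is a simple $(\fl,K')$-module. Every submodule is the sum of its generalized $z$-eigenspaces.
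Let $S$ be a non-zero submodule on which $z$ has a single eigenvalue $s$.
Since $M$ is simple, $M=U(\bar\fn)S$. Hence, all eigenvalues of $z$ on $M$ lie in $s-\Z_{\ge0}$, and $S$ is the full generalized $s$-eigenspace of $M$.
These properties determine $s$ and $S$, whence the claim.

Now apply Kostant's case of (S) to $\fg''$. It shows that $M^0$ is simple under the joint action of $(\fg',K')$ and the center $\mathfrak Z$ of $U(\fg'')$.
As a $(\fg',K')$-module $M^0$ has finite length, so its endomorphism algebra is finite-dimensional.
Thus, the commutative algebra $\mathfrak Z$ has a non-zero common eigenspace in $M^0$, which must be all of $M^0$. The lemma follows.
\end{proof}

\subsection{}
We have shown that $D^d(\pi)$ is irreducible. It remains to find its partition.

Let $S$ be any non-zero $(\fg',K')$-submodule of $M$ of finite length.
Then, $M=U(\fg)S$ is an increasing union of quotients of modules $S\otimes Y'$, with $Y'$ a finite-dimensional representation of $G'$.
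It follows that the variety of the annihilator of $S$ in $U(\fg')$ does not depend on $S$. Denote it by $X(\pi)$.

If $\pi\to\pi'$, then $\W(\pi)$ embeds in $\W(\pi')\otimes Y$, and $\W(\pi')$ embeds in $\W(\pi)\otimes Y^*$.
Hence, $X(\pi)=X(\pi')$. For basic $\Pi$ we may take $S=\W(\Pi)^I$.
By (D2), $X(\Pi)$ is then the closure of the orbit of type $(\lambda_2,\dots,\lambda_l)$.
By Lemma \ref{lem: chain}, the same is true for $X(\pi)$.

Taking $S=M^0$ we complete the proof of Theorem \ref{thm: main}. Taking $S=M^I$ we also get
\begin{equation}\label{eq: Epart}
E^d(\pi)\in\M^{\le(\lambda_2,\dots,\lambda_l)}.
\end{equation}

\section{Generalized Whittaker models}\label{sec: MW}

In this section we prove Theorem \ref{thm: MW}.

\subsection{}
By (D1) and \eqref{eq: Epart}, $E^{\lambda_1}$ is an exact functor from $\M^{\le\lambda}$ to $\M^{\le(\lambda_2,\dots,\lambda_l)}$.
Using (D1)--(D3) and induction on $l$, we recover the following facts, which are contained in \cite{GGS}.
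On $\M^{\le\lambda}$ the functor $\Wh_\lambda$ is exact and finite-dimensional.
It kills the irreducible representations with partition $<\lambda$.
It is one-dimensional on any product of characters whose sizes form the transpose of $\lambda$.

We now use the second triple, for which $\W(\pi)^I=\Wh_\lambda(\pi)$.
By the above and (S), the hypotheses of Proposition \ref{prop: simple} hold.
Thus, $\W(\pi)$ is a simple $\fg$-module for every irreducible $\pi$ with partition $\lambda$.
By (S), this is the first assertion of Theorem \ref{thm: MW}.

\subsection{}
For the dimension formula we use a lemma of Choquet--Deny type.

\begin{lemma}\label{lem: convex}
Let $L$ be a Levi subgroup of $G_n$. Let $p$ be an additive, non-negative function on algebraic representations of $L$ such that
\[
p(Z\otimes Y|_L)=\dim Y\cdot p(Z)
\]
for all algebraic representations $Z$ of $L$ and $Y$ of $G_n$. Then, $p(Z)=p(1)\dim Z$ for all $Z$.
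\end{lemma}

\begin{proof}
Every irreducible $Z$ is a summand of some $Y|_L$, and then $p(Z)\le p(1)\dim Y$.
Thus, we may assume that $p(1)=1$, and the set of such $p$ is convex and compact for pointwise convergence.
By the Krein--Milman theorem, it suffices to consider an extreme point $p$.

If $Y|_L=Z\oplus Z'$, then $\dim Y\cdot p=p(Z\otimes\cdot)+p(Z'\otimes\cdot)$, and both summands satisfy the hypotheses of the lemma.
Hence, $p(Z\otimes\cdot)=p(Z)p$. So $p$ is a homomorphism of the representation ring of $L$.
It is therefore the trace of a semisimple element $t$ of the complexification of $L$.
Since $\tr Y(t)=\dim Y$ for all $Y$, we have $t=1$.
\end{proof}

For $\pi\in\M^{\le\lambda}$ let $m_1(\pi)=\dim\Wh_\lambda(\pi)$, and let $m_2(\pi)$ be the multiplicity
of the orbit of type $\lambda$ in the associated cycle of $\pi$.
Both functions are additive and non-negative, and both vanish on irreducible representations with partition $<\lambda$. Moreover,
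\[
m_i(\pi\otimes Y)=\dim Y\cdot m_i(\pi)
\]
for algebraic $Y$. For $m_2$ this is clear from the definition, by tensoring a good filtration with $Y$.
For $m_1$, use \eqref{eq: tensor}, a $\fu$-stable flag in $Y^*$, and the vanishing of the higher $\psi_\lambda$-twisted $\fu$-cohomology
of $I$-torsion $\fg$-modules \cite{GG}.

Let $\Pi=\Ind_Q^{G_n}\chi$ be basic with partition $\lambda$, where $Q$ has Levi subgroup $L$.
We know that $m_1(\Pi)=1$. We also have $m_2(\Pi)=1$. This follows from the formula for the wave front cycle of an induced representation
\cite{Ba} and from \cite{SV}, because in $\GL_n$ the centralizer of a Richardson element lies in the parabolic subgroup.
Applying Lemma \ref{lem: convex} to $Z\mapsto m_i(\Ind_Q^{G_n}(\chi\otimes Z))$, we get
\[
m_1(\Ind_Q^{G_n}(\chi\otimes Z))=\dim Z=m_2(\Ind_Q^{G_n}(\chi\otimes Z)).
\]
The submodule of $\Gr^+$ generated by $\Pi$ consists of linear combinations of these induced representations.
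Hence, $m_1=m_2$ on it. On the submodule generated by a basic representation with partition $<\lambda$, both functions vanish.
By Corollary \ref{cor: span}, $m_1=m_2$ on $\Gr^+_{\le\lambda}$. Since the base points are arbitrary, Theorem \ref{thm: MW} follows.

\section{The classification}\label{sec: class}

Here we prove Theorem \ref{thm: class}. We first count arrays, and then construct a representation from each one.

\subsection{}
The \emph{type} of a character of $F^*$ is its coset modulo the algebraic characters.
Each class contains two types if $F=\R$, and one if $F=\C$.
The \emph{symbol} of a finite family of characters consists of the multiset of their entries, for each $\iota$, and the multiset of their types.

The generic constituent of a principal series depends only on the symbol of the inducing characters.
Indeed, two families with the same symbol are related by permutations and by the following moves on a pair of characters of the same class.
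If $F=\R$, exchange their types and keep the entries. If $F=\C$, exchange their antiholomorphic entries.
Either move changes the principal series of $G_2$ by a linear combination of finite-dimensional representations,
and a product with a finite-dimensional factor on $G_2$ has no generic constituent.

Call two arrays \emph{equivalent} if their corresponding rows have the same symbols.
Equivalent arrays give the same representation of $M_\lambda$.
The infinitesimal character of an array is the union of those of its members.

\begin{lemma}\label{lem: count}
Fix $\lambda$ and an infinitesimal character $\xi$. The number of irreducible representations with partition $\lambda$ and infinitesimal character $\xi$
equals the number of equivalence classes of arrays of shape $\lambda$ with infinitesimal character $\xi$.
Moreover, inequivalent arrays give non-isomorphic representations of $M_\lambda$.
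\end{lemma}

\begin{proof}
Choose the base points so that $\xi$ is in range.
All characters in a column of an array have the same class, and the type of $\chi_{i,j}\abs{\cdot}^{i-1}$ does not depend on $i$.
The columns of class $c$ form a Young diagram $\mu^c$, and $\sum_c\mu^c=\lambda$.
For each $\iota$, their entries fill this diagram with strictly decreasing columns.
Sorting each row in weakly decreasing order preserves this property.

Thus, an equivalence class of arrays amounts to the following two data.
\begin{itemize}
\item For each type and each $m$, the number of columns of length $m$ whose top character has that type.
Equivalently, a basic representation $\Pi$ with partition $\lambda$. It determines the shapes $\mu^c$.
\item For each $c$ and $\iota$, a tableau of shape $\mu^c$ with entries in $c$, weakly decreasing along rows and strictly decreasing along columns.
\end{itemize}
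For given $\Pi$, the number of families of tableaux with content $\xi$ is the dimension of the $\xi$-weight space of $\bigotimes_{c,\iota}S_{\mu^c}$.
The first assertion now follows from Corollary \ref{cor: span}.

Take $\lambda=(n)$. By the subquotient theorem, every generic irreducible representation is the generic constituent of a principal series.
By the first assertion, the resulting surjection from symbols to generic representations is a bijection.
Applying this to each row, we obtain the second assertion.
\end{proof}

\subsection{}
\begin{lemma}\label{lem: exist}
Let $\sigma$ arise from an array of shape $\lambda$. Then, there is an irreducible $\pi$ with the same infinitesimal character as the array,
such that $\lambda(\pi)=\lambda$ and $\sigma(\pi)=\sigma$.
\end{lemma}

\begin{proof}
Replace the array by an equivalent one, and renumber its columns, so that the columns of each class are consecutive and form sorted tableaux as above.
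The columns need no longer be ordered by length. Let $m_j$ be the length of the $j$-th column, $j=1,\dots,d$.

By the definition of $\succ$, the principal series $I_j=\chi_{m_j,j}\times\dots\times\chi_{1,j}$ has a finite-dimensional subrepresentation $Z_j$.
Put
\[
\Sigma=Z_1\times\dots\times Z_d\subset I_1\times\dots\times I_d.
\]
Thus, $\Sigma\in\M^{\le\lambda}$ is induced from a finite-dimensional representation of a parabolic subgroup $Q$.
Let $\rho_i$ be the product of the characters in the $i$-th row, in the order of the columns, and let $\rho=\rho_l\otimes\dots\otimes\rho_1$.

Consider the standard intertwining operator
\[
A:I_1\times\dots\times I_d\to\rho_l\times\dots\times\rho_1=\Ind_{P_\lambda}^{G_n}\rho.
\]
It is a product of rank one operators. These move $\chi_{i,j}$ to the right of $\chi_{i',j'}$, for the pairs with $j<j'$ and $i<i'$.
If the two characters have different classes, then the rank one operator has no pole.
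If they have the same class, then for each $\iota$ the entry at $(i,j)$ is at least the entry at $(i,j')$, which exceeds the entry at $(i',j')$.
In this case the defining integral converges. Thus, $A$ is holomorphic at our parameters.

Let $\ell$ be the linear form obtained by composing $A$, evaluation at the identity, and the Jacquet integral of $\rho$, which is entire.
It is the analytic continuation of an integral over a Schubert cell $S$ of the flag variety.
The inversions of the corresponding permutation are the pairs with $j<j'$ and $i\le i'$.
None of them lies within a column. Hence, $S$ projects isomorphically onto a Schubert cell of $Q\backslash G_n$,
which is a locally closed submanifold.
It follows that the restrictions to $S$ of the elements of $\Sigma$ include all compactly supported smooth functions.
For such an element, the flat section through it is compactly supported on $S$ as well, so $\ell$ is given by the integral itself.
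Therefore, $\ell$ does not vanish on $\Sigma$.

By Frobenius reciprocity, $A$ defines a map $J_\lambda(\Sigma)\to\rho$.
We have just seen that its image has a non-zero Whittaker functional.
The only generic constituent of $\rho$ is $\sigma$, so $\sigma$ is a constituent of $J_\lambda(\Sigma)$.
Since $J_\lambda$ is right exact, $\sigma$ is a constituent of $J_\lambda(\pi)$ for some irreducible constituent $\pi$ of $\Sigma$.

Then, $D^{\lambda_l}\cdots D^{\lambda_1}(\pi)\ne0$. This space is a quotient of $E^{\lambda_l}\cdots E^{\lambda_1}(\pi)$,
so $\Wh_\lambda(\pi)\ne0$ by (D3). As $\lambda(\pi)\le\lambda$, and $\Wh_\lambda$ kills irreducible representations with smaller partition,
we have $\lambda(\pi)=\lambda$. Finally, $\sigma(\pi)=\sigma$ by the definition of $\sigma(\pi)$.
\end{proof}

Fix $\lambda$ and $\xi$. Let $\mathcal A$ be the finite set of irreducible representations with partition $\lambda$ and infinitesimal character $\xi$.
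Let $\mathcal B$ be the set of representations of $M_\lambda$ that arise from arrays of shape $\lambda$ with infinitesimal character $\xi$.
By Lemma \ref{lem: exist}, the image of $\mathcal A$ under $\pi\mapsto\sigma(\pi)$ contains $\mathcal B$.
By Lemma \ref{lem: count}, the two sets have the same size. Hence, $\pi\mapsto\sigma(\pi)$ is a bijection from $\mathcal A$ onto $\mathcal B$.
This proves Theorem \ref{thm: class}.

\end{document}
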